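\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\sph}{{\mathbb S}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Xx}{{\mathcal X}}
\newcommand{\Hh}{{\mathcal H}}
\newcommand{\Rr}{{\mathcal R}}
\newcommand{\Aa}{{\mathcal A}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\Cont}{{\mathcal C}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\EO}{\mathrm{EO}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\veps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\step}[1]{\medskip\noindent{\sc Step #1.}}

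\begin{document}

\title{Polynomial maps between spheres in every stable homotopy class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which homotopy classes of maps between round spheres contain a real polynomial map, a problem that goes back to Baum (1967) and Wood (1968). We solve its stable form: {\em every element of the stable homotopy groups of spheres is represented by a polynomial map $\sph^{k+s}\to\sph^k$}. The proof has three ingredients: a polynomial model of the class on a hyperboloid, provided by real motivic homotopy theory; a comparison of this model with a rational one; and a strong approximation theorem for the compact orthogonal group, which removes the poles of the latter.

We deduce two consequences: (1) {\em for each $s\geq1$ there are infinitely many $k$ such that the polynomial maps are dense in $\Cont^\infty(\sph^{k+s},\sph^k)$}, and (2) {\em every closed stably parallelizable manifold is a regular fiber of a polynomial map between spheres}.
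\end{abstract}

\maketitle

\section{Introduction}\label{s1}

The first essential maps between spheres of different dimensions, found by Hopf in the 1930s, are given by quadratic polynomials. Since then the homotopy groups of spheres have been computed by methods that rarely produce a map, let alone a formula.

Let $\sph^n\subset\R^{n+1}$ be the unit sphere. A map $\sph^n\to\sph^k$ is {\em polynomial} if it is the restriction of a polynomial map $\R^{n+1}\to\R^{k+1}$. It is {\em regular} if its components are quotients of polynomials whose denominators have no zeros on $\sph^n$. We denote the $s$th stable homotopy group of spheres by $\pi_s$, so $\pi_s=\pi_{k+s}(\sph^k)$ for $k\geq s+2$. This group is finite if $s\geq1$.

Baum \cite{ba} asked whether some simple class of polynomial maps carries the stable homotopy of spheres, and Wood \cite{w1} began the study of the classes that contain a polynomial map in the above sense (see \cite{abh} for the history). Wood proved that all polynomial maps $\sph^n\to\sph^k$ are constant if $k<2^j\leq n$ for some $j$. Thus, the dimensions cannot be prescribed, and the stable problem reads as follows.

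\begin{prob}\label{prob}
Given $\alpha\in\pi_s$, is there for some $k$ a polynomial map $\sph^{k+s}\to\sph^k$ that represents $\alpha$?
\end{prob}

\subsection{State of the art}
For $s=0$ the answer is positive: odd-dimensional spheres have polynomial self-maps of each degree \cite{w1}. On even-dimensional spheres, odd degrees were realized in \cite{tu} and all degrees very recently in \cite{wp}. For $s\geq1$ the classical source of examples is the Hopf construction on an orthogonal multiplication, which gives elements of the image of the $J$-homomorphism. We know of no earlier result that goes beyond these elements and their compositions. More is known once the problem is relaxed.

\subsubsection{Enlarging the target}
Baum \cite{ba} represented all stable classes by polynomial maps $\sph^n\to\R^{k+1}\setminus\{0\}$. To land in the sphere one has to divide by the norm, and the result is no longer polynomial. Wood \cite{w2} proposed to replace the spheres by their complexifications. These quadrics are motivic spheres, and motivic homotopy theory has been applied to his question with success \cite{afh,abh}. However, a polynomial map between complex quadrics need not preserve the real points.

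\subsubsection{Allowing denominators}
Regular maps are much more flexible, and they are known to represent many classes \cite{bk,ban}. The difficulty in Problem \ref{prob} is that no poles are allowed, not even at the complex points of the source.

\subsection{Main results}
We give a positive answer to Problem \ref{prob}.

\begin{thm}[Polynomial representatives]\label{main}
For each $s\geq1$ there is an infinite arithmetic progression of integers $k\geq s+2$ such that every element of $\pi_{k+s}(\sph^k)$ is represented by a polynomial map $\sph^{k+s}\to\sph^k$.
\end{thm}

The proof gives no explicit value of $k$. In particular, we do not decide whether Wood's obstruction is the only one for a given pair of dimensions.

\subsubsection{Key results}
Fix $s\geq1$ and an even integer $m\geq4$. Consider the real hyperboloid
$$
Y:=\{(x,z)\in\A^{m+s}\times\A^m:\ x\cdot x-z\cdot z=1\}
$$
and the sphere $K:=\{(x,z)\in Y(\C):\ x\text{ real},\ z\text{ purely imaginary}\}$. The group $C_2$ acts on $K$ and on $\C^m$ by complex conjugation. Each continuous map $u:\sph^{m+s-1}\to\R^m\setminus\{0\}$ has an equivariant suspension
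$$
u^\sharp:K\to\C^m\setminus\{0\},\quad(x,z)\mapsto|x|\,u(x/|x|)+z.
$$
We also use the split quadric $\Sigma_e:=\{(\xi,\zeta)\in\A^e\times\A^e:\ \xi\cdot\zeta=1\}$. All morphisms are defined over $\R$, and $\Oo(Y)$ is the ring of real polynomial functions on $Y$.

\begin{thm}[Polynomial models]\label{models}
Let $\alpha\in\pi_s$. For each large enough even $m$ there exist morphisms $\varphi^+:\Sigma_{m+s}\to\A^m\setminus\{0\}$ and $\varphi:Y\to\A^m\setminus\{0\}$ such that the map $u(x):=\varphi^+(x,x)$ on $\sph^{m+s-1}$ represents $\alpha$, and $\varphi|_K$ is equivariantly homotopic to $u^\sharp$.
\end{thm}

The second result says that $\varphi$ is equivalent to a map of a very special form, away from a hypersurface that meets neither $K$ nor $Y(\R)$. We write $E_m$ for the group generated by the elementary $m\times m$ matrices.

\begin{thm}[Comparison]\label{comp}
In the situation of Theorem \ref{models} there exist a polynomial map $h:\R^{m+s}\to\R^m$ and a function $D\in\Oo(Y)$ without zeros on $K\cup Y(\R)$ such that:
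\begin{itemize}
\item[(i)] $|h(x)|>|x|$ if $|x|\geq1$, and $h|_{\sph^{m+s-1}}$ represents $\alpha$.
\item[(ii)] $\varphi=\veps\cdot(h(x)+z)$ for some $\veps\in E_m(\Oo(Y)[1/D])$.
\end{itemize}
\end{thm}

From $h$ we obtain a regular map between two much larger spheres. Along its poles $-1$ is a sum of few squares, so the equation of the target splits there and $\varphi$ supplies a local model without poles. The third result allows us to glue both maps. If $R$ is a ring and $f\in R$, we denote by $\widehat R$ the $f$-adic completion, and we give $\SO_N(\widehat R)$ the $f$-adic topology.

\begin{thm}[Strong approximation]\label{strong}
Let $f\in\R[t_1,\ldots,t_a]$ be positive on $\R^a$. There exists $\ell$ with the following property. Let $M$ be a positive multiple of $2^\ell$, let $N\geq M+2$ and let $R$ be the ring of polynomial functions on the unit sphere of $\R^a\times\R^M$. Then the null-homotopic elements $g\in\SO_N(R)$ with $g\equiv1\bmod f$ are dense in $\{g\in\SO_N(\widehat R):\ g\equiv1\bmod f\}$.
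\end{thm}

\subsection{Two consequences}
Theorem \ref{main} can be improved to a Weierstrass theorem for maps between spheres.

\begin{cor}\label{cor1}
For each $s\geq1$ there is an infinite arithmetic progression of integers $k$ such that the polynomial maps are dense in $\Cont^\infty(\sph^{k+s},\sph^k)$.
\end{cor}

A regular fiber of a map between spheres is stably parallelizable. For polynomial maps there is no further restriction, so all exotic spheres occur.

\begin{cor}\label{cor2}
Every closed stably parallelizable manifold of dimension $s\geq1$ is diffeomorphic to a regular fiber of a polynomial map $\sph^{k+s}\to\sph^k$ for some $k$.
\end{cor}

\subsection{Structure of the article}
Section \ref{s2} contains some facts on unimodular rows and the results of homotopy theory that we quote. Theorem \ref{models} is proved in Section \ref{s3}, which is the only place where motivic methods are used. Theorem \ref{comp} is proved in Section \ref{s4}. In Section \ref{s5} we prove Theorems \ref{strong} and \ref{main}, and in Section \ref{s6} the two corollaries.

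\section{Unimodular rows and preliminary results}\label{s2}

\subsection{Unimodular rows}
Let $\Lambda$ be a commutative $\R$-algebra and $e\geq3$. We call $\xi\in\Lambda^e$ a {\em (unimodular) row} if it has a {\em dual} $\zeta$, that is, $(\xi,\zeta)\in\Sigma_e(\Lambda)$. A morphism $Y\to\A^m\setminus\{0\}$ is the same as a row over $\Oo(Y)$. We write $\sim$ for the equivalence relation generated by $\xi(0)\sim\xi(1)$, where $\xi(t)$ is a row over $\Lambda[t]$. Let $\EO_e(\Lambda)$ be the group generated by the maps
\begin{equation}\label{gen}
(\xi,\zeta)\mapsto(\xi+S\zeta,\zeta)\quad\text{and}\quad(\xi,\zeta)\mapsto(\xi,\zeta+S\xi),
\end{equation}
where $S$ is skew-symmetric. Its elements preserve $\xi\cdot\zeta$ and are joined to the identity by polynomial paths.

\begin{lem}\label{rows}
{\rm(i)} The group $\EO_e(\Lambda)$ contains the maps $(\xi,\zeta)\mapsto(B\xi,(B^T)^{-1}\zeta)$, where either $B\in E_e(\Lambda)$, or $B$ multiplies an even number of coordinates by the same unit.

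{\rm(ii)} Two points of $\Sigma_e(\Lambda)$ with the same first component lie in the same $\EO_e(\Lambda)$-orbit.

{\rm(iii)} If $e$ is even and $\xi\cdot v$, $\xi'\cdot v$ are units for some $v\in\Lambda^e$, then $\xi\sim\xi'$.

{\rm(iv)} If $\Lambda$ is a localization of a smooth $\R$-algebra and $\xi\sim\xi'$, then $\xi'\in E_e(\Lambda)\xi$.
\end{lem}
\begin{proof}
(i) An elementary matrix $B$ corresponds to a commutator of two maps \eqref{gen}. The maps \eqref{gen} that involve only the indices $1,2$ act on the pair of vectors $(\xi_1,\xi_2)$, $(\zeta_2,-\zeta_1)$ through $E_2(\Lambda)$. This group contains $\operatorname{diag}(t,t^{-1})$ for each unit $t$.

(ii) If $\zeta,\zeta'$ are duals of $\xi$, take $S:=(\zeta'-\zeta)\zeta^T-\zeta(\zeta'-\zeta)^T$.

(iii) By (i) we may assume $\xi\cdot v=\xi'\cdot v=1$. Then $(1-t)\xi+t\xi'$ is a row.

(iv) This is Fasel's theorem \cite[Thm.2.1]{fa}, combined with the fact that a chain of homotopies involves finitely many denominators.
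\end{proof}

\subsection{Clifford multiplication}\label{cliff}
If $2^\ell$ divides $M$, there exist anticommuting skew-symmetric orthogonal $M\times M$ matrices $J_1,\ldots,J_\ell$. For a vector $p$ with at most $\ell$ entries we write $J(p):=\sum_ip_iJ_i$. Then $J(p)^TJ(p)=-J(p)^2=|p|^2$, where $|p|^2:=p\cdot p$. The {\em Hopf map}
$$
\Theta:\R^\ell\times\R^M\to\R^{1+M},\quad(w_1,w_2)\mapsto(|w_1|^2-|w_2|^2,\,2J(w_1)w_2)
$$
takes unit vectors to unit vectors.

\subsection{Regular functions on $Y$}
Let $\Rr$ be the localization of $\Oo(Y)$ at the functions without zeros on $Y(\R)$. Let $\Aa\subset\Rr$ be the localization at the functions without zeros on $K\cup Y(\R)$. The function $\nu:=x\cdot x$ satisfies $0\leq\nu\leq1$ on $K$, and it is proper and $\geq1$ on $Y(\R)$. On both sets the equation $\nu=1$ defines the sphere $K\cap Y(\R)=\sph^{m+s-1}$. By the \L ojasiewicz inequality \cite[Prop.2.6.2]{bcr}, each continuous semialgebraic function on $Y(\R)$ is bounded by a constant times a power of $\nu$.

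\begin{lem}\label{approx}
Let $a\in\Rr$ and let $\beta:K\to\C$ be a continuous equivariant function that agrees with $a$ on $K\cap Y(\R)$. For all $\veps>0$ and $j\geq0$ there exists $c\in\Aa$ such that $|c-\beta|<\veps$ on $K$ and $|c-a|<\veps\nu^{-j}$ on $Y(\R)$.
\end{lem}
\begin{proof}
Write $a=p/q$, where $q$ is even in $z$ and has no zeros on $Y(\R)$. Then $q$ is real on $K$, so $c_1:=pq/(q^2+\delta(1+\nu)^{-i})\in\Aa$ for $\delta>0$. If $i$ is large and $\delta$ is small, $|c_1-a|<\frac\veps4\nu^{-j}$ on $Y(\R)$. Hence $|\beta-c_1|<\frac\veps3$ on $K\cap\{\nu\geq1-2\delta'\}$ for some $0<\delta'<\frac12$. By Weierstrass' theorem and averaging over $C_2$, there exists $p_1\in\Oo(Y)$ with $|p_1-(\beta-c_1)|<\frac\veps3$ on $K$. Take
$$
c:=c_1+\frac{p_1}{1+(\nu/(1-\delta'))^{2n}}
$$
for $n$ large.
\end{proof}

\subsection{Results from homotopy theory}\label{facts}
We work in the stable motivic homotopy category over $\R$, with unit $\one$ and $T:=S^{2,1}$. We denote by $H^{p,q}$ motivic cohomology with coefficients in $\Z/2$, and by $\rho\in H^{1,1}(\R)$ the class of $-1$. Taking complex points defines a monoidal realization functor to $C_2$-spectra that preserves colimits \cite{ho}.

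Let $\Xx_r$ be the \v Cech simplicial scheme of the projective Pfister quadric $\{x_1^2+\cdots+x_{2^r}^2=0\}$. In particular $\Xx_1$ is the \v Cech simplicial scheme of $\operatorname{Spec}\C$. There are maps $\Xx_r\to\Xx_{r+1}$, and $\Xx_i\times\Xx_r\simeq\Xx_{\min(i,r)}$. We use the following known results.

\begin{itemize}
\item[(F1)] Each element of $[W,\one]$, where $W$ is a compact pointed motivic space, comes from a map $T^m\wedge W\to T^m$ for large $m$ \cite{v1}. Each motivic homotopy class of maps from a smooth affine variety to $\A^m\setminus\{0\}\simeq S^{2m-1,m}$ contains a morphism \cite[\S4.2]{ahw}.

\item[(F2)] Over $\C$, the affine quadric $\{w_1^2+\cdots+w_s^2=1\}$ is equivalent to $S^{s-1,\lfloor s/2\rfloor}$ \cite{adf}. Complex realization $\pi_{t,w}(\one_\C)\to\pi_t$ is an isomorphism if $t\geq1$ and $-1\leq w\leq\frac t2+1$ \cite[\S1]{gw}.

\item[(F3)] For a finite $C_2$-complex, the map from equivariant stable cohomotopy to Borel cohomotopy is the completion at the augmentation ideal of the Burnside ring \cite{lin,ahjm}. Thus, it is injective on the $2$-primary part if the first group is finite.

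\item[(F4)] We have $H^{p,q}(\Xx_r)=H^{p,q}(\R)$ for $p\leq q$ \cite{v2}. The part with $p>q$ has the basis
$$
\rho^a\mu^bQ_I\delta\qquad(a,b\geq0,\ I\subset\{0,\ldots,r-2\}),
$$
where $\delta\in H^{r,r-1}$, $Q_I$ is the product of the Milnor operations $Q_l$ with $l\in I$, and $\mu:=Q_0\cdots Q_{r-2}\delta$. This is the case of the symbol $\rho^r$ in the computation of Orlov--Vishik--Voevodsky and Yagita \cite{ovv,ya}, as stated in \cite[Thm.3.5]{vi}.

\item[(F5)] The motive of a smooth projective real quadric is a sum of twists $(q)[2q]$ of the unit and of the Rost motives $\mathsf R_i$, because real quadratic forms are excellent \cite{km}. The motive $\mathsf R_i$ is a summand of the motive of a quadric without real points. There is a triangle $M(\Xx_i)(d)[2d]\to\mathsf R_i\to M(\Xx_i)$, where $d:=2^{i-1}-1$ \cite[\S4]{v2}.

\item[(F6)] The spectrum $\MGL$ is the limit of its slice tower. Its slices are $\Sigma^{2q,q}H\Z\otimes L_q$, compatibly with the action of the Lazard ring $L=\MGL_{2*,*}$ \cite[\S8]{hoy}.

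\item[(F7)] The spectrum $\one/2$ is the totalization of $\MGL^{\wedge(\bullet+1)}/2$. Indeed, this totalization is its $\eta$-completion \cite[Thm.2.2]{bo}. Over $\R$, the $2$-completion of a very effective spectrum has the same homotopy groups as its $(2,\eta)$-completion \cite[Thm.5.1]{bh}. Applied to suitable suspensions of the duals of smooth varieties, this shows that $\one/2$ is $\eta$-complete.
\end{itemize}

\section{Building polynomial models on hyperboloids}\label{s3}

The purpose of this section is to prove Theorem \ref{models}. We have to show that certain $C_2$-equivariant stable classes are motivic. For motivic spheres such comparisons are due to Dugger--Isaksen and Belmont--Guillou--Isaksen \cite{di,bgi}, but we need one for a sphere built from anisotropic quadrics. We obtain it from a vanishing result, in which Pfister neighbors are used much as in Voevodsky's proof of the Milnor conjecture \cite{v2}.

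\subsection{A vanishing result}
We say that a spectrum $E$ {\em vanishes on $W$ up to degree $c$} if $[W,\Sigma^{2q+j,q}E]=0$ for all $q\in\Z$ and all $j\leq c$. This property is preserved by colimits and extensions in $W$, by limits and extensions in $E$, and by smashing either of them with a power of $T$. Let $\widetilde\Xx$ be the cofiber of $\Xx_{1+}\to\one$.

\begin{prop}\label{vanish}
Let $P$ be a smooth projective real quadric or a point. Then $\one/2$ vanishes on $P_+\wedge\widetilde\Xx$ up to degree $1$.
\end{prop}
\begin{proof}
Let $F_r$ be the cofiber of $\Xx_{r+}\to\Xx_{r+1,+}$ and let $F_\infty$ be the cofiber of $\operatorname{colim}_r\Xx_{r+}\to\one$. The spectrum $\widetilde\Xx$ is built from the $F_r$, for $1\leq r\leq\infty$, by extensions and a sequential colimit. It is therefore enough to treat each $P_+\wedge F_r$.

\step1 We claim: {\em $H\Z/2$ vanishes on $F_r$ up to degree $2-r$, and on $F_\infty$ in all degrees.}

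The bidegree $(p,q)$ of the element $\rho^a\mu^bQ_I\delta$ of (F4) satisfies
$$
p-q=1+\sum_{l\in I}2^l+2^{r-1}b,\qquad p-2q=2-r+|I|+b-a.
$$
Hence, for $p>q$ the group $H^{p,q}(\Xx_r)$ has dimension at most $1$, and it has dimension $1$ if $p-2q\leq2-r$.

The ring $H^{*,*}(\Xx_1)$ is the \'etale cohomology of $\R$ in each weight $q\geq0$, so it is a domain. The boundary map of Rost's triangle (F5) is a multiple of $\mu$, for degree reasons. Its \'etale realization is non-zero, because a variety without real points has bounded \'etale cohomology, whereas $\operatorname{Spec}\R$ does not. Thus $\mu$ has non-zero image in $H^{*,*}(\Xx_1)$. The same holds for each $Q_I\delta$, since the remaining Milnor operations take it to $\mu$. So $H^{*,*}(\Xx_r)\to H^{*,*}(\Xx_1)$ is injective.

Consequently, $H^{p,q}(\Xx_{r+1})\to H^{p,q}(\Xx_r)$ is always injective, and it is bijective if $p-2q\leq1-r$. This proves the claim for finite $r$. For $F_\infty$ it suffices to note that $H^{p,q}(\Xx_r)=H^{p,q}(\R)$ as soon as $r>q+1$.

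\step2 {\em The same holds for $P_+\wedge F_r$ and $P_+\wedge F_\infty$.} The spectrum $\Xx_{i+}\wedge F_r$ is zero if $i\leq r\leq\infty$, and it is $F_r$ if $i>r$. By (F5), the motive of $P_+\wedge F_r$ is an iterated extension of twists $(q)[2q]$ of the motive of $F_r$.

\step3 We claim: {\em $\MGL/2$ vanishes on $W:=P_+\wedge F_r$ up to degree $1$.}

For $r=\infty$ this follows from Step 2 and (F6), so let $r$ be finite. For $1\leq l\leq r-1$ let $P_l$ be the anisotropic real quadric of dimension $d:=2^l-1$, and let $v_l\in L$ be its class. Its characteristic number $s_d$ equals $2(d+2-2^d)\equiv2\bmod4$. Hence $v_1,\ldots,v_{r-1}$ are part of a system of polynomial generators of $L/2$. By (F6), $\MGL/(2,v_1,\ldots,v_{r-1})$ is the limit of its slice tower, and its slices are finite sums of spectra $\Sigma^{2q,q}H\Z/2$. By Step 2 it vanishes on $W$ up to degree $2-r$.

The quadric $P_l$ is contained in the $r$th Pfister quadric, so $P_{l+}\wedge W=0$. The class $v_l$ factors through the fundamental class $T^d\to\MGL\wedge P_{l+}$, so it acts as zero on $\MGL\wedge W$. For each $\MGL$-module $E$ we obtain a surjection
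$$
[W,\Sigma^{2q+j,q}E/v_l]\to[W,\Sigma^{2(q+d)+j+1,\,q+d}E].
$$
Thus, if $E/v_l$ vanishes on $W$ up to degree $c$, then $E$ does so up to degree $c+1$. We apply this $r-1$ times and the claim follows.

\step4 By the Thom isomorphism, $\MGL^{\wedge(n+1)}/2$ is a sum of spectra $\Sigma^{2q,q}\MGL/2$ with $q\geq0$, finitely many for each $q$. Their connectivities tend to infinity, so the sum is also the product. Hence all terms of the cosimplicial spectrum in (F7) vanish on $W$ up to degree $1$, and so does $\one/2$, as required.
\end{proof}

\subsection{Realization of equivariant classes}
Let $Q:=\{w\in\A^s:\ w\cdot w=1\}$, pointed at $(1,0,\ldots,0)$.

\begin{prop}\label{onto}
Let $W$ be either $T^s$ or $\Sigma Q$. Then realization maps $[W,\one]$ onto the group $\Pi$ of $C_2$-equivariant stable maps $W(\C)\to S^0$.
\end{prop}
\begin{proof}
Both $W(\C)$ and $W(\R)$ are homotopy equivalent to spheres of positive dimension, so $\Pi$ is finite.

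\step1 {\em The odd part.} The group $\Pi[\frac12]$ is the direct sum of the image of the transfer and a subgroup that is mapped isomorphically onto $\pi_s[\frac12]$ by geometric fixed points. By (F2), $W_\C$ is $S^{2s,s}$ or $S^{s,\lfloor s/2\rfloor}$, and each non-equivariant class is motivic over $\C$. Hence each transfer is motivic over $\R$.

There is a map $W\to T^s$ that is an equivalence on real points, namely the identity or the suspension of $Q\subset\A^s\setminus\{0\}$. Compose it with $\eta^s:T^s\to S^s$ and with a constant class $\beta\in\pi_s$. On real points we get $\pm2^s\beta$. So the image of $[W,\one]$ contains the odd part of $\Pi$.

\step2 {\em The $2$-primary part.} Let $\beta\in\Pi$ be killed by $2^a$. The space of maps $W\wedge\Xx_{1+}\to\one$ is the homotopy fixed point space of the space of maps $W_\C\to\one_\C$. By (F2), realization identifies the latter with the space of stable maps $W(\C)\to S^0$. Therefore the Borel class of $\beta$ is the realization of a map $\beta_1:W\wedge\Xx_{1+}\to\one$ with $2^a\beta_1=0$. Lift $\beta_1$ to the fiber $\Sigma^{-1}\one/2^a$ of multiplication by $2^a$. The obstruction to extending this lift to $W$ lies in $[W\wedge\widetilde\Xx,\one/2^a]$.

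We claim: {\em this group is zero.} For $W=T^s$ this is Proposition \ref{vanish} for a point. For $W=\Sigma Q$, let $\ol Q$ be the projective closure of $Q$ and let $P:=\ol Q\setminus Q$. By purity, $\Sigma Q_+$ is an extension of $\Sigma\ol Q_+$ by a Thom space over $P$, and $\Sigma Q$ is a retract of $\Sigma Q_+$. Steps 3 and 4 of the previous proof apply to Thom spaces over $P$, by the Thom isomorphism for $\MGL$. The claim follows.

We obtain an element of $[W,\one]$ that is killed by $2^a$ and has the same Borel class as $\beta$. By (F3) its realization is $\beta$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{models}]
Let $\phi:S^{j+s}\to S^j$ represent $\alpha$. The map $\phi\wedge\phi$, with $C_2$ exchanging the factors, defines an equivariant stable map $T^s(\C)\to S^0$ whose fixed-point class is $\alpha$. We have $\Sigma_{m+s}\simeq T^s\wedge(\A^m\setminus\{0\})$. By Proposition \ref{onto} and (F1), for some large $m$ there is a morphism $\varphi^+:\Sigma_{m+s}\to\A^m\setminus\{0\}$ such that $u(x):=\varphi^+(x,x)$ represents $\alpha$.

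Write $x=(x',w)\in\A^m\times\A^s$ and put
\begin{equation}\label{coord}
\xi:=x'+z,\qquad\zeta:=x'-z,\qquad\text{so that}\quad Y=\{\xi\cdot\zeta+w\cdot w=1\}.
\end{equation}
The subvariety $\{\xi=0\}=Q\times\A^m$ of $Y$ has trivial normal bundle. Purity gives a map $Y\to T^m\wedge Q_+\to T^m\wedge Q$. On $K=\{(\xi,w)\in\C^m\times\R^s:\ \|\xi\|^2+\|w\|^2=1\}$ its realization has degree $\pm1$, both on the whole sphere and on the fixed sphere. So it is an equivariant stable equivalence. As $T^m\wedge Q\simeq\Sigma Q\wedge(\A^m\setminus\{0\})$, Proposition \ref{onto} and (F1) provide, for some large $m$, a morphism $\varphi:Y\to\A^m\setminus\{0\}$ such that $\varphi|_K$ represents the class $\alpha$ with trivial action. This is also the stable class of $u^\sharp$.

Finally, we can pass from $m$ to $m+1$ in both constructions: extend the components of $\varphi$, or of $\varphi^+$, to polynomials on the ambient space, and append the new coordinate $\xi_{m+1}$. Up to homotopy this suspends $u$ once, and it suspends $\varphi|_K$ and $u^\sharp$ by the regular representation $\C$ of $C_2$. After finitely many such steps, $\varphi|_K$ and $u^\sharp$ are equivariantly homotopic, as required.
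\end{proof}

\section{Proof of Theorem \ref{comp}}\label{s4}

For a compact real locus, homotopic rows of regular functions are equivalent, as in Swan's work on projective modules \cite{sw}. The set $Y(\R)$ is not compact. We overcome this by means of a bounded regular map that is homotopic to the identity, and of the second model $\varphi^+$.

\subsection{A bounded deformation of the hyperboloid}
We keep the coordinates \eqref{coord}.

\begin{lem}\label{bounded}
Let $\varphi,\psi$ be rows of length $m$ over $\Oo(Y)$ that define homotopic maps $Y(\R)\to\R^m\setminus\{0\}$. Then $\varphi\sim\psi$ over $\Rr$.
\end{lem}
\begin{proof}
Put $\lambda:=1+|\zeta|^2$, $\kappa:=\lambda^2|\xi|^2$ and
$$
\pi=(\xi',\zeta',w'):=\frac1{1+\kappa}\Big(\lambda\xi,\ \frac\zeta\lambda+2(1+w_1)\lambda\xi,\ w-\kappa e_1\Big).
$$
Both $\xi'\cdot\zeta'$ and $1-|w'|^2$ equal $(\xi\cdot\zeta+2\kappa(1+w_1))/(1+\kappa)^2$, so $\pi\in Y(\Rr)$. On $Y(\R)$ we have $|w|^2\leq1+|\xi||\zeta|\leq1+\sqrt\kappa$. Hence the three numerators are bounded by a constant times $1+\kappa$, and $\pi(Y(\R))$ lies in a compact set $C\subset Y(\R)$.

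We claim: {\em $\pi$ is joined to the identity $(\xi,\zeta,w)$ by a chain of points of $Y(\Rr[t])$.}

The vector $w'-w$ is a multiple of $|\xi|^2$. So $w_t:=w+t(w'-w)$ satisfies $1-|w_t|^2=\xi\cdot\zeta+p(t)|\xi|^2$ for some $p\in\Rr[t]$ with $p(0)=0$. The path $(\xi,\zeta+p(t)\xi,w_t)$ joins the identity to a point $(\xi,\zeta_1,w')$. As $m$ is even and $\theta:=\lambda/(1+\kappa)$ is a unit, Lemma \ref{rows}(i) joins this point to $(\theta\xi,\theta^{-1}\zeta_1,w')$. The latter differs from $\pi$ only in its second component, and we join them by a segment.

The rows $\varphi,\psi$ are unimodular on all of $Y$, so the claim gives $\varphi\sim\varphi\circ\pi$ and $\psi\sim\psi\circ\pi$. Subdivide a homotopy from $\varphi$ to $\psi$ and approximate it on $C$. We get polynomial maps $p_0=\varphi,p_1,\ldots,p_j=\psi$ with $p_i\cdot p_{i+1}>0$ on $C$. By Lemma \ref{rows}(iii), $p_i\circ\pi\sim p_{i+1}\circ\pi$ over $\Rr$ for each $i$, as required.
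\end{proof}

\subsection{Comparison of the two models}

\begin{proof}[Proof of Theorem \ref{comp}]
Define $h(x):=c\,|x|^{2j}\varphi^+(x,x/|x|^2)$, where $c>0$. For large $j$ this is a polynomial map, and it has no zeros on $\R^{m+s}\setminus\{0\}$. By the \L ojasiewicz inequality, (i) holds if $c$ and $j$ are large enough. Put $r:=h(x)+z$. On $Y(\R)$ we have $|z|<|x|<|h|$, so $r\cdot h>0$. On $K$, the map $r$ has no zeros and it is linearly homotopic to $u^\sharp$.

\step1 We claim: {\em $\varphi\sim r$ over $\Rr$.}

Consider the row $\psi:=\varphi^+((\xi,w),(\zeta,w))$ over $\Oo(Y)$. The set $Y(\R)$ deformation retracts onto the sphere $\{z=0\}$, on which $\psi=u$ and $\varphi$ is homotopic to $u$. By Lemma \ref{bounded}, $\varphi\sim\psi$.

If we choose a dual of a row of length $m+s$ and apply $\varphi^+$, we get a well-defined map on equivalence classes of rows, because two duals are joined by a segment. Let us check that $(\xi,w)\sim x$ over $\Rr$. The function $\theta:=1+x'\cdot z/|x|^2$ is positive on $Y(\R)$. The rows $(\xi,w)$ and $\theta x$ have the same inner product $\theta|x|^2$ with $x$, so the segment between them is a row. As $\theta-1$ belongs to the ideal generated by the entries of $\theta x'$, elementary operations take $\theta x=(\theta x',\theta w)$ to $(\theta x',w)$. Finally, $(\theta x',w)\sim x$ by Lemma \ref{rows}(i).

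Consequently, $\psi\sim\varphi^+(x,x/|x|^2)$. By Lemma \ref{rows}(i) and (iii), the latter row is equivalent to $h$, and $h\sim r$.

\step2 {\em Reduction to a row that is close to $r$ on $Y(\R)$.} By Lemma \ref{rows}(iv), $r=\veps_0\varphi$ for some $\veps_0\in E_m(\Rr)$. Write $\veps_0$ as a product of elementary matrices. Use Lemma \ref{approx} to approximate their entries on $Y(\R)$ by elements of $\Aa$, with an error that decays as a high power of $\nu$. All the functions involved, including $1/|r|$, have polynomial growth. So we find $\veps_1\in E_m(\Aa)$ such that $\varphi_1:=\veps_1\varphi$ satisfies
\begin{equation}\label{close}
|\varphi_1-r|<\tfrac12|r|\quad\text{on }Y(\R).
\end{equation}
On $K$, the map $\varphi_1$ is equivariantly homotopic to $\varphi$, hence to $r$.

\step3 {\em Choice of a homotopy.} Restriction to the fixed sphere is a fibration from the space of equivariant maps $K\to\C^m\setminus\{0\}$ to the space of maps $\sph^{m+s-1}\to\R^m\setminus\{0\}$. It has the section $v\mapsto v^\sharp$, and $r$ is joined to this section inside its fiber. Hence the fibration is surjective on the fundamental groups based at $r$. It follows that each path from the restriction of $\varphi_1$ to the restriction of $r$ lifts to a path from $\varphi_1$ to $r$. We apply this to the segment. We obtain an equivariant homotopy
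$$
F_t:K\cup Y(\R)\to\C^m\setminus\{0\},\qquad F_0=\varphi_1,\quad F_1=r,
$$
such that $F_t=(1-t)\varphi_1+tr$ on $Y(\R)$.

\step4 We claim: {\em $\varphi_1\sim r$ over $\Aa$.}

By \eqref{close} and the compactness of $K$, there exist $0=t_0<\cdots<t_n=1$ such that $\|F_{t_{i+1}}-F_{t_i}\|<\frac1{10}\|F_{t_i}\|$ on $K\cup Y(\R)$. Lemma \ref{approx} provides $r_i,v_i\in\Aa^m$ that approximate $F_{t_i}$ and its complex conjugate, respectively, with an error smaller than $\frac1{10}\|F_{t_i}\|$ on $K\cup Y(\R)$. We may take $r_0=\varphi_1$ and $r_n=r$. Then $r_i\cdot v_i$ and $r_{i+1}\cdot v_i$ have positive real part on $K\cup Y(\R)$, so they are units of $\Aa$. The claim follows from Lemma \ref{rows}(iii).

By Lemma \ref{rows}(iv), $\varphi\in E_m(\Aa)r$. A common denominator $D$ of the elementary matrices involved satisfies (ii), as required.
\end{proof}

\section{Proofs of Theorems \ref{strong} and \ref{main}}\label{s5}

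\subsection{Polynomial rotations}
Let $M$ be a positive multiple of $2^\ell$, where $\ell\geq\max(a+1,3)$, and let $N\geq M+2$. Let $R$ be the ring of polynomial functions on the sphere $\{(t,v)\in\R^a\times\R^M:\ |t|^2+|v|^2=1\}$. The null-homotopic elements of $\SO_N(R)$ form a normal subgroup $\Hh_0$ of $\mathrm O_N(R)$. For a unit vector $e$ we denote the reflection $1-2ee^T$ by $\tau_e$.

\begin{lem}\label{module}
Let $C$ be a commutative $R$-algebra and let $\mathfrak m\subset\so_N(C)$ be an additive subgroup that is stable under conjugation by $\mathrm O_N(R)$. Then $\mathfrak m$ consists of all skew-symmetric matrices with entries in some $R$-submodule $I$ of $C$.
\end{lem}
\begin{proof}
The differences $\operatorname{Ad}g-\operatorname{Ad}g'$, for $g,g'\in\SO_N(\R)$, generate a path-connected additive subgroup of $\operatorname{End}(\so_N(\R))$, that is, a linear subspace. The adjoint representation is absolutely irreducible, so by Burnside's theorem this subspace is a non-zero two-sided ideal. Hence it is the whole algebra. It follows that $\mathfrak m=\so_N(\R)\otimes I$ for a real subspace $I\subset C$.

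The subalgebra $R':=\{c\in R:\ cI\subset I\}$ contains the matrix coefficients of $\operatorname{Ad}\tau_e$ for each unit vector $e\in R^N$. Among them are the products $-2e_ie_j$ with $i\neq j$. Take
$$
e:=\tfrac1{\sqrt2}(1,\Theta(w),0),\qquad w=(w_1,w_2):=\tfrac1{\sqrt2}B(1,t,0,v),
$$
where $B\in\mathrm O_{\ell+M}(\R)$ and the zeros fill the remaining coordinates. We deduce that $|w_1|^2-|w_2|^2\in R'$ for each $B$. The rotations of this quadratic form, together with $|w|^2$, span all quadratic forms. So $R'$ contains all quadratic forms in $(1,t,v)$, and $R'=R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{strong}]
Choose $\veps>0$ such that $\veps f^2<1$ on the unit ball of $\R^a$. By Schm\"udgen's theorem \cite{sc} there are vectors of polynomials $p(t),p'(t)$ with
$$
\veps(2-\veps f^2)=|p|^2+|p'|^2(1-|t|^2).
$$
Choose $\ell\geq\max(a+1,3)$ larger than the lengths of $p$ and $p'$. For $j\geq1$ define
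$$
\mathfrak m_j:=\{(g-1)/f^j\bmod f:\ g\in\Hh_0,\ g\equiv1\bmod f^j\}\subset\so_N(R/f).
$$
This is an additive subgroup, stable under conjugation by $\mathrm O_N(R)$. By successive approximation, it is enough to show that $\mathfrak m_j=\so_N(R/f)$ for all $j$. Group commutators give $[\mathfrak m_1,\mathfrak m_j]\subset\mathfrak m_{j+1}$, and $\so_N$ is perfect. So we only have to treat $j=1$. By Lemma \ref{module}, $\mathfrak m_1$ consists of the skew-symmetric matrices with entries in an ideal $I\subset R/f$.

Consider $\omega:=(0,p,J(p')v)\in R^\ell\times R^M$, where $p$ is completed with zeros. As $|v|^2=1-|t|^2$, we have $|\omega|^2=\veps(2-\veps f^2)$. Hence
$$
w:=(1-\veps f^2)e_1+f\omega
$$
is a unit vector. It is null-homotopic, because its first coordinate is positive. Let $B\in\mathrm O_{\ell+M}(\R)$ fix $e_1$, and let $\omega_B$ be the vector of the last $M$ coordinates of $B\omega$. The unit vector $e:=(\Theta(Bw),0)\in R^N$ is null-homotopic and satisfies
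$$
e\equiv e_1+f\omega'\bmod f^2,\qquad\text{where }\omega':=(0,2J_1\omega_B,0).
$$
Thus $\tau_e\tau_{e_1}\in\Hh_0$, and $\tau_e\tau_{e_1}\equiv1+2f(\omega'e_1^T-e_1\omega'^T)\bmod f^2$. Therefore $I$ contains the entries of $\omega_B$ for each $B$, so it contains all the entries of $\omega$. As $|\omega|^2\equiv2\veps\bmod f$, we conclude that $I=R/f$, as required.
\end{proof}

\subsection{Removing the poles}
We are ready to prove the main result. The contraction argument of Step 4 is modeled on the classical proofs of strong approximation for isotropic groups \cite[Ch.7]{pr}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\alpha\in\pi_s$ and take $m,\varphi,h,D$ as in Theorems \ref{models} and \ref{comp}. After replacing $D$ by $D(x,z)D(x,-z)$, we may assume $D=\widetilde D(x,-zz^T)$. Here $\widetilde D(x,G)$ is a polynomial in $x$ and in the entries of a symmetric $m\times m$ matrix $G$.

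\step1 {\em Choice of the divisor.} Each real symmetric matrix of rank at most $1$ has the form $-zz^T$, where $z$ is either real or purely imaginary. As $D$ has no zeros on $K\cup Y(\R)$, the equations
$$
\widetilde D(x,G)=0,\qquad\operatorname{rk}G\leq1,\qquad|x|^2+\operatorname{tr}G=1
$$
have no real solution. By the real Nullstellensatz \cite[Cor.4.1.8]{bcr}, the ideal that they generate contains a polynomial $f_1(x,G)$ equal to $1$ plus a sum of squares.

By Theorem \ref{comp}(i), the polynomial $g:=|h|^2+1-|x|^2$ is positive on $\R^{m+s}$. By the Positivstellensatz \cite[Cor.4.4.3]{bcr}, $\sigma g=f_2$, where $\sigma$ and $f_2-1$ are sums of squares in $\R[x]$. Hence $1/g=\sigma f_2/f_2^2=|q|^2$ for a vector $q$ with entries in $\R[x][1/f_2]$.

Put $f:=f_1f_2$. Then $f=1+|b|^2$ for a vector of polynomials $b(x,G)$, and
\begin{equation}\label{div}
D\ \text{ divides }\ f(x,-zz^T)\ \text{ in }\Oo(Y).
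\end{equation}

\step2 {\em A regular representative.} Let $d:=2^{\ell_1+\ell_2}$, where $\ell_1,\ell_2\geq1$ bound the lengths of $b$ and $q$. By letting Clifford matrices act on the two factors of $\R^{2^{\ell_1}}\otimes\R^{2^{\ell_2}}$, we get commuting skew-symmetric $d\times d$ matrices $J(b)$ and $c$ such that
$$
J(b)^2=-|b|^2,\qquad c^2=-1/g.
$$
Let $m'>m$ be even and identify $\R^N$, for $N:=2dm'$, with the space of $m'\times2d$ matrices. Let $V=(V'\,|\,V'')$ be such a matrix, split into two blocks of $d$ columns. The first $m$ entries of its first column are $h(x)$, and its other $N-m$ entries are new variables, which we denote by $y$. Consider the sphere
$$
\sph:=\{|x|^2+|y|^2=1\}=\sph^{N-1+s}
$$
and its ring $R$ of polynomial functions. We have $|V|^2=g$ on $\sph$.

Let $V_j\in\R^m$ consist of the first $m$ entries of the $j$th column of $V$. We substitute $G:=\sum_{j=2}^{2d}V_jV_j^T$ in $f$ and $b$. Then $f$ is a positive polynomial in the $a:=2dm+s$ variables $x,V_2,\ldots,V_{2d}$, and it does not depend on $m'$. The number of remaining variables is $M:=2d(m'-m)$, and $N\geq M+2$. Let $\ell\geq1$ be given by Theorem \ref{strong}, and take any $m'>m$ with $m'\equiv m\bmod2^\ell$. Define
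$$
U:=(V'c\,|\,V''c)\in R_f^N.
$$
This is a unit vector, that is, a regular map $\sph\to\sph^{N-1}$. The matrix $c$ is invertible and depends continuously on $x\in\R^{m+s}$, so it can be deformed to a constant matrix. Thus $U$ is homotopic to $(h(x),y)$, up to a linear isomorphism of the target. After a reflection of the source, if necessary, $U$ represents $\alpha$. If $f$ is a unit of $R$, then $U$ is polynomial, so we assume that it is not.

\step3 {\em A model without poles.} Let $t\in\widehat R$ be the square root of $1-f=-|b|^2$ that is congruent to $1$ modulo $f$. The matrix $\Omega:=J(b)/t$ satisfies $\Omega\Omega^T=-1$. On $\widehat R^N$ we use the linear coordinates
$$
(X'\,|\,X'')\mapsto(X'+X''\Omega,\ X'-X''\Omega),
$$
in which the standard quadratic form is the pairing of the two components. In this way the unit vectors are the points of $\Sigma_e$, where $e:=N/2$, and $\EO_e(\widehat R_f)\subset\SO_N(\widehat R_f)$.

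We claim: {\em the orbit of $U$ under $\EO_e(\widehat R_f)$ contains a unit vector $U_0\in\widehat R^N$.}

Put $Z:=V''\Omega$ and $\Xi:=V'+Z$. As $c$ commutes with $\Omega$, the first component of $U$ is $\Xi c$. The map $\Xi\mapsto\Xi c$ is given by an even number of diagonal blocks $c^T$. By Whitehead's lemma, two such blocks differ from $\operatorname{diag}(c^2,1)$ by elementary matrices, and $c^2$ multiplies $d$ coordinates by the unit $-1/g$. By Lemma \ref{rows}(i), we may replace the row $\Xi c$ by $\Xi$.

Let $z\in\widehat R^m$ consist of the first $m$ entries of the first column of $Z$. The corresponding entries of $\Xi$ form the vector $h(x)+z$. Let $I\subset\widehat R$ be the ideal generated by all the other entries of $\Xi$. Modulo $I$, the matrices $Z$ and $-V'$ agree in those other positions. As $V''V''^T=-ZZ^T$, we deduce
$$
G\equiv-zz^T,\qquad|x|^2-z\cdot z\equiv1\pmod I.
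$$
So $(x,z)$ defines a homomorphism $\Oo(Y)\to\widehat R/I$. By \eqref{div} it extends to a homomorphism $\Oo(Y)[1/D]\to\widehat R_f/I\widehat R_f$. The image of the matrix $\veps$ of Theorem \ref{comp}(ii) lifts to $E_m(\widehat R_f)$. We apply this lift to the entries $h(x)+z$, and then subtract multiples of the generators of $I$. The result is the row $\Xi_0$ obtained from $\Xi$ by replacing $h(x)+z$ with $\varphi(x,z)$, where $\varphi$ is extended to the ambient space of $Y$.

The vector $\varphi(x,z)$ is unimodular over $\widehat R/I$, so $\Xi_0$ is unimodular over $\widehat R$. Together with a dual it defines a unit vector $U_0\in\widehat R^N$. The claim follows from Lemma \ref{rows}(i) and (ii).

\step4 Let $\Hh\subset\SO_N(R_f)$ be the group of regular maps that are null-homotopic on $\sph$. Put $\Gamma_j:=\{\gamma\in\SO_N(\widehat R):\ \gamma\equiv1\bmod f^j\}$. These subgroups are a basis of neighborhoods of $1$ for a group topology on $\SO_N(\widehat R_f)$. We claim: {\em $\EO_e(\widehat R_f)\subset\Gamma_1\Hh$.}

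By Theorem \ref{strong}, the closure $\ol\Hh$ of $\Hh$ contains the open subgroup $\Gamma_1$. So $\ol\Hh=\Gamma_1\Hh$, and this is a group. Consider the skew-adjoint map
$$
A:(X'\,|\,X'')\mapsto(X''J(b)\,|\,-X'J(b)^T),
$$
which satisfies $A^2=-|b|^2$. Its Cayley transform $B:=(1+A)(1-A)^{-1}=(1+A)^2/f$ belongs to $\Hh$, as we see by contracting $A$ to $0$. In the coordinates of Step 3, $A$ multiplies the two components by $t$ and $-t$. Hence $B$ multiplies them by $\varpi^{-1}$ and $\varpi$, where
$$
\varpi:=\frac{1-t}{1+t}=\frac f{(1+t)^2}
$$
is $f$ times a unit of $\widehat R$. Conjugation by $B$ therefore multiplies the matrix $S$ of a generator \eqref{gen} by $\varpi^2$ or by $\varpi^{-2}$. Thus each generator is conjugate, by a power of $B$, to an element of $\Gamma_1$. So it belongs to $\ol\Hh$.

\step5 {\em Conclusion.} By Steps 3 and 4, $U_0=\gamma\gamma'U$ for some $\gamma\in\Gamma_1$ and $\gamma'\in\Hh$. Then
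$$
\gamma'U=\gamma^{-1}U_0\in R_f^N\cap\widehat R^N=R^N,
$$
where the last equality holds because $R/f^j=\widehat R/f^j$ for all $j$. So $\gamma'U$ is a polynomial map $\sph^{N-1+s}\to\sph^{N-1}$. It is homotopic to $U$, because $\gamma'$ is null-homotopic.

As $\pi_s$ is finite, we can choose the same $m$, $d$ and $\ell$ for all its elements. Then each $k=2dm'-1$ with $m'>m$ and $m'\equiv m\bmod2^\ell$ serves for all of them, as required.
\end{proof}

\section{Two applications of the main result}\label{s6}

\subsection{Polynomial approximation}
We keep the sphere $\sph$, the ring $R$ and the integer $N=k+1$ of the previous proof, to which Lemma \ref{module} applies.

\begin{proof}[Proof of Corollary \ref{cor1}]
Fix $r\geq0$ and let $\ol\Hh_0$ be the closure of $\Hh_0$ in the Banach Lie group $\Cont^r(\sph,\SO_N(\R))$. Define
$$
\mathfrak m:=\{X\in\so_N(\Cont^r(\sph)):\ \exp(tX)\in\ol\Hh_0\text{ for all }t\in\R\}.
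$$
By the Trotter product formula this is a closed additive subgroup. It is stable under conjugation by $\mathrm O_N(R)$ and contains the constant matrices. By Lemma \ref{module} it contains $\so_N(R)$, so by Weierstrass' theorem it is the whole Lie algebra. Hence $\ol\Hh_0$ contains the identity component of $\Cont^r(\sph,\SO_N(\R))$.

Let $\phi:\sph\to\sph^k$ be smooth. By Theorem \ref{main} it is homotopic to a polynomial map $P$. Lifting a smooth homotopy along $\SO_N(\R)\to\sph^k$, we get $\phi=\gamma P$ for some $\gamma$ in the identity component. If $\gamma_j\in\Hh_0$ converge to $\gamma$, the polynomial maps $\gamma_jP$ converge to $\phi$ in the $\Cont^r$ topology, as required.
\end{proof}

\subsection{Fibers of polynomial maps}

\begin{proof}[Proof of Corollary \ref{cor2}]
Take $k\geq s+2$ as in Corollary \ref{cor1}. The given manifold embeds in $\sph^{k+s}$ with trivial normal bundle. By the Pontryagin--Thom construction it is the fiber of a smooth map $\phi:\sph^{k+s}\to\sph^k$ over a regular value $p$. If a polynomial map is close enough to $\phi$ in the $\Cont^1$ topology, then $p$ is one of its regular values and its fiber over $p$ is isotopic to $\phi^{-1}(p)$, as required.
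\end{proof}

\begin{thebibliography}{AHJM}

\bibitem[AHJM]{ahjm} J.F. Adams, J.-P. Haeberly, S. Jackowski, J.P. May: A generalization of the Segal conjecture. {\em Topology} {\bf27} (1988), 7--21.

\bibitem[ABH]{abh} A. Asok, T. Bachmann, M.J. Hopkins: Algebraic vs. analytic: a survey. arXiv:2607.26190.

\bibitem[ADF]{adf} A. Asok, B. Doran, J. Fasel: Smooth models of motivic spheres and the clutching construction. {\em Int. Math. Res. Not.} (2017), no. 6, 1890--1925.

\bibitem[AFH]{afh} A. Asok, J. Fasel, M.J. Hopkins: Algebraic vector bundles and $p$-local $\A^1$-homotopy theory. arXiv:2008.03363.

\bibitem[AHW]{ahw} A. Asok, M. Hoyois, M. Wendt: Affine representability results in $\A^1$-homotopy theory II: principal bundles and homogeneous spaces. {\em Geom. Topol.} {\bf22} (2018), 1181--1225.

\bibitem[BH]{bh} T. Bachmann, M.J. Hopkins: $\eta$-periodic motivic stable homotopy theory over fields. arXiv:2005.06778.

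\bibitem[B\O]{bo} T. Bachmann, P.A. \O stv\ae r: Topological models for stable motivic invariants of regular number rings. {\em Forum Math. Sigma} {\bf10} (2022).

\bibitem[Ban]{ban} J. Banecki: Algebraic homotopy classes. arXiv:2402.05205.

\bibitem[Bau]{ba} P.F. Baum: Quadratic maps and stable homotopy groups of spheres. {\em Illinois J. Math.} {\bf11} (1967), 586--595.

\bibitem[BGI]{bgi} E. Belmont, B.J. Guillou, D.C. Isaksen: $C_2$-equivariant and $\R$-motivic stable stems, II. arXiv:2001.02251.

\bibitem[BCR]{bcr} J. Bochnak, M. Coste, M.-F. Roy: {\em Real algebraic geometry}. Springer, Berlin, 1998.

\bibitem[BK]{bk} J. Bochnak, W. Kucharz: Realization of homotopy classes by algebraic mappings. {\em J. Reine Angew. Math.} {\bf377} (1987), 159--169.

\bibitem[DI]{di} D. Dugger, D.C. Isaksen: $\Z/2$-equivariant and $\R$-motivic stable stems. arXiv:1603.09305.

\bibitem[Fa]{fa} J. Fasel: Some remarks on orbit sets of unimodular rows. {\em Comment. Math. Helv.} {\bf86} (2011), 13--39.

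\bibitem[GW]{gw} S. Gant, B. Williams: Motivic homotopy groups of spheres and free summands of stably free modules. arXiv:2510.10033.

\bibitem[HO]{ho} J. Heller, K. Ormsby: Galois equivariance and stable motivic homotopy theory. {\em Trans. Amer. Math. Soc.} {\bf368} (2016), 8047--8077.

\bibitem[Ho]{hoy} M. Hoyois: From algebraic cobordism to motivic cohomology. {\em J. Reine Angew. Math.} {\bf702} (2015), 173--226.

\bibitem[KM]{km} N. Karpenko, A. Merkurjev: Rost projectors and Steenrod operations. {\em Doc. Math.} {\bf7} (2002), 481--493.

\bibitem[Li]{lin} W.-H. Lin: On conjectures of Mahowald, Segal and Sullivan. {\em Math. Proc. Cambridge Philos. Soc.} {\bf87} (1980), 449--458.

\bibitem[OVV]{ovv} D. Orlov, A. Vishik, V. Voevodsky: An exact sequence for $K^M_*/2$ with applications to quadratic forms. {\em Ann. of Math.} {\bf165} (2007), 1--13.

\bibitem[PR]{pr} V. Platonov, A. Rapinchuk: {\em Algebraic groups and number theory}. Academic Press, Boston, 1994.

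\bibitem[Sc]{sc} K. Schm\"udgen: The $K$-moment problem for compact semi-algebraic sets. {\em Math. Ann.} {\bf289} (1991), 203--206.

\bibitem[Sw]{sw} R.G. Swan: Topological examples of projective modules. {\em Trans. Amer. Math. Soc.} {\bf230} (1977), 201--234.

\bibitem[Tu]{tu} F.-J. Turiel: Polynomial maps and even dimensional spheres. {\em Proc. Amer. Math. Soc.} {\bf135} (2007), 2665--2667.

\bibitem[Vi]{vi} A. Vishik: Isotropic motives. {\em J. Inst. Math. Jussieu} {\bf21} (2022), 1271--1330.

\bibitem[V1]{v1} V. Voevodsky: $\A^1$-homotopy theory. {\em Doc. Math.}, Extra Vol. ICM 1998, I, 579--604.

\bibitem[V2]{v2} V. Voevodsky: Motivic cohomology with $\Z/2$-coefficients. {\em Publ. Math. Inst. Hautes \'Etudes Sci.} {\bf98} (2003), 59--104.

\bibitem[W1]{w1} R. Wood: Polynomial maps from spheres to spheres. {\em Invent. Math.} {\bf5} (1968), 163--168.

\bibitem[W2]{w2} R. Wood: Polynomial maps of affine quadrics. {\em Bull. London Math. Soc.} {\bf25} (1993), 491--497.

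\bibitem[WP]{wp} {\em The Wood problem on polynomial maps from a sphere to itself}. Preprint, arXiv:2612.42817.

\bibitem[Ya]{ya} N. Yagita: Applications of Atiyah--Hirzebruch spectral sequences for motivic cobordism. {\em Proc. London Math. Soc.} {\bf90} (2005), 783--816.

\end{thebibliography}

\end{document}
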